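\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\avg}[1]{\left\langle#1\right\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\title[The Lyapunov exponent at large coupling on the line]{Large coupling asymptotics of the Lyapunov exponent for analytic quasiperiodic Schr\"odinger operators on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For analytic quasiperiodic operators $-d^2/dt^2+\lambda V(x+t\omega)$ on the real line, large coupling is known to produce a positive Lyapunov exponent near the bottom of the spectrum. We show that, for typical $V$ and \emph{every} rationally independent $\omega$, it does so at all energies below $\lambda(\max V-\epsilon)$, and we find the asymptotics of the exponent uniformly in the energy. For an arbitrary nonperiodic $V$ and almost every $\omega$, the asymptotics hold away from a discrete set of rescaled energies. As a corollary, for typical $V$, the transition from Anderson localization to absolutely continuous spectrum takes place at energy $\lambda(\max V+o(1))$.
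\end{abstract}

\maketitle

A quasiperiodic Schr\"odinger operator on the line is obtained by sampling a function on a torus along a linear flow. Let $d\geq2$, let $\T^d=\R^d/\Z^d$, and let $V:\T^d\to\R$ be real analytic and nonconstant. Given a frequency $\omega\in\R^d\setminus\set{0}$, a phase $x\in\T^d$ and a coupling constant $\lambda>0$, consider
\begin{equation}\label{eq:H}
H_{\lambda,\omega,x}=-\frac{d^2}{dt^2}+\lambda V(x+t\omega)\qquad\text{on }L^2(\R).
\end{equation}
We measure energy in units of $\lambda$ and put $h=\lambda^{-1/2}$, so that $H_{\lambda,\omega,x}\psi=\lambda E\psi$ reads
\begin{equation}\label{eq:ODE}
h^2\psi''=q\psi,\qquad q(t)=V(x+t\omega)-E.
\end{equation}
Let $M_T(x)\in SL(2,\R)$ be the matrix which carries $(\psi,h\psi')$ from time $0$ to time $T$. These matrices form a cocycle over the flow, with Lyapunov exponent
\begin{equation}
L(\lambda,\omega,E)=\lim_{T\to\infty}\frac1T\int_{\T^d}\ln\norm{M_T(x)}\,dx\ \geq 0.
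\end{equation}

For the analogous operators on $\Z$, large coupling makes the Lyapunov exponent positive at every energy and every frequency \cite{Herman,SS,Bourgain}. On the line this cannot be so, because for Diophantine $\omega$ the spectrum is absolutely continuous at high energies \cite{Eliasson}. Positivity has been proved near the bottom of the spectrum \cite{FSW,SS,Bj1,Bj2}. This leaves open what happens in between, and where the transition occurs. Even for $V=\cos2\pi x_1+\cos2\pi x_2$, we know of no answer in the literature.

Classical mechanics suggests one. A particle with energy $E<\max V$ is trapped, and tunnelling through a barrier costs a factor $\exp(-h^{-1}\int\sqrt q)$. One therefore expects $\lambda^{-1/2}L$ to approach
\begin{equation}
\ell(E)=\int_{\T^d}\sqrt{(V(x)-E)_+}\,dx,
\end{equation}
which is positive exactly when $E<\max V$. This reasoning ignores resonances between the wells. For a periodic potential it is wrong at every point of the spectrum below the maximum. In this paper we prove that it is right in the quasiperiodic case. We do so by adapting the method with which Bourgain \cite{Bourgain} and Powell \cite{Powell} proved continuity of the Lyapunov exponent for arbitrary frequency vectors.

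We need some notation. Let $C_\rho$ be the Banach space of real functions on $\T^d$ which extend holomorphically to the strip $|\Im z_j|<\rho$ and continuously to its closure. A frequency is \emph{rationally independent} if $k\cdot\omega\neq0$ for all $k\in\Z^d\setminus\set0$. Put
\begin{equation}
E^*(\omega)=\min_{x\in\T^d}\,\sup_{t\in\R}V(x+t\omega),\qquad E_*=\min_{|\omega|=1}E^*(\omega).
\end{equation}
The minima exist by lower semicontinuity. We have $E^*(\omega)=\max V$ for rationally independent $\omega$, and $E_*>\min V$ unless $V$ equals its minimum along a whole line.

\begin{Remark}
We write $\avg f=\int_{\T^d}f$ and $\partial_\omega=\omega\cdot\nabla$. For $k\in\Z^d$, $|k|$ is the maximum norm, and for a set, $|\cdot|$ is Lebesgue measure. The positive constants $C$ and $c$ may change from line to line. Prevalence is meant in the sense of \cite{HSY}.
\end{Remark}

Our main result is the following.

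\begin{thm}\label{Thm:Main}
For every $\rho>0$ there is a residual and prevalent set $\cG\subset C_\rho$, containing $\cos2\pi x_1+\cos2\pi x_2$ when $d=2$, such that the following hold for all $V\in\cG$ and $\eps>0$.
\begin{enumerate}
\item[(a)] For every rationally independent $\omega$,
\[
\lim_{\lambda\to\infty}\ \sup_{E\in\R}\left|\lambda^{-1/2}L(\lambda,\omega,E)-\ell(E)\right|=0.
\]
The convergence is uniform on compact sets of rationally independent frequencies. In particular, for large $\lambda$ we have $L(\lambda,\omega,E)\geq c\sqrt\lambda$ at all $E\leq\max V-\eps$.
\item[(b)] On $E\leq E_*-\eps$, the convergence $\lambda^{-1/2}L\to\ell$ holds uniformly over all frequencies $0<|\omega|\leq1$, rationally dependent or not.
\end{enumerate}
\end{thm}

Theorem \ref{Thm:Main} comes from a statement about every analytic $V$. A \emph{well} of $(x,\omega,E)$ is a bounded interval $(a,b)$ on which $q<0$ and whose endpoints are simple zeros of $q$. A well persists under small changes of $(x,\omega,E)$, and its \emph{action}
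\begin{equation}
S(x,\omega,E)=\int_a^b\sqrt{E-V(x+t\omega)}\,dt
\end{equation}
is an analytic function of these parameters. We call the well \emph{rigid} if $S(\cdot,\omega,E)$ is constant near $x$. We call an energy $E$ \emph{flat} if the analytic set $\set{V=E,\ \nabla V=0}$ has dimension $d-1$. The \emph{exceptional set} $\cE(V,\omega)\subset[\min V,\max V]$ consists of the flat energies and the energies at which there is a rigid well.

\begin{thm}\label{Thm:General}
Let $\omega_0\neq0$ and $E_0<E^*(\omega_0)$, and suppose $E_0\notin\cE(V,\omega_0)$. Then
\[
\lambda^{-1/2}L(\lambda,\omega,E)\to\ell(E_0)\qquad\text{as }(\lambda,\omega,E)\to(\infty,\omega_0,E_0).
\]
\end{thm}

\begin{thm}\label{Thm:Exceptional}
The exceptional set has the following properties.
\begin{enumerate}
\item[(a)] Suppose the critical set of $V$ has dimension at most $d-2$. Then for every $\omega\neq0$ and every $E_1<E^*(\omega)$, the set $\cE(V,\omega)\cap(-\infty,E_1)$ is finite.
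\item[(b)] Suppose only that $V$ is not of the form $V_0(k\cdot x)$ with $k\in\Z^d$. Then the same conclusion holds for all $\omega$ outside a countable union of hyperplanes.
\item[(c)] For a residual and prevalent set of $V\in C_\rho$, the set $\cE(V,\omega)$ is empty for every $\omega\neq0$.
\end{enumerate}
\end{thm}

\begin{Remark}
Some nondegeneracy is needed. If $V=V_0(k\cdot x)$ and $k\cdot\omega\ne0$, then \eqref{eq:H} is periodic, every well is rigid, and $L$ vanishes on the spectrum. For every other $V$ and almost every $\omega$, the two theorems give $\lambda^{-1/2}L\to\ell$ locally uniformly away from a set of energies which can accumulate only at $\max V$. We do not know whether the asymptotics can really fail at these isolated energies.
\end{Remark}

\begin{Remark}
The closest earlier results are the following.
\begin{enumerate}
\item For two cosines and large $\lambda$, Fr\"ohlich, Spencer and Wittwer \cite{FSW} proved localization at the bottom of the spectrum for Diophantine $\omega$. Sorets and Spencer \cite{SS} proved $L>0$ on certain intervals of low energies.
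\item Bjerkl\"ov proved positivity at the bottom of the spectrum for Diophantine $\omega$, for analytic potentials in \cite{Bj1} and for a class of smooth two-frequency potentials in \cite{Bj2}. You and Zhou \cite{YZ} obtained coexistence of spectral types for two frequencies.
\item Fedotov and Klopp \cite{FK} computed the Lyapunov exponent in terms of tunnelling actions in a different limit, that of a fixed periodic potential plus a slowly varying cosine.
\item The intermediate energies for \eqref{eq:H} were explored numerically in \cite{BS,PS}.
\item Convergence in an averaged sense over the energy is a much softer matter (see \cite{Avila} for a lattice analogue). It does not distinguish quasiperiodic from periodic potentials, and so it does not control $L$ on the spectrum.
\end{enumerate}
\end{Remark}

We give two applications. The first is a continuum version of Bourgain's frequency-independent lower bound \cite{Bourgain}. It covers a range of unscaled energies of length proportional to $\lambda$, with no arithmetic condition and no exceptional energies.

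\begin{cor}\label{Cor:Bottom}
Suppose the set where $V$ attains its minimum has dimension at most $d-2$ and contains no line (for instance, it is finite). Then there are $c,\lambda_0>0$, depending only on $V$, such that $L(\lambda,\omega,E)\geq c\sqrt\lambda$ whenever $\lambda\geq\lambda_0$, $0<|\omega|\leq1$ and $E\leq\min V+c$.
\end{cor}

The second locates the metal--insulator transition. For $0<\kappa<1$ and $\tau>d$, let $DC$ be the set of $\alpha\in[0,1]^{d-1}$ with $\operatorname{dist}(k\cdot\alpha,\Z)\geq\kappa|k|^{-\tau}$ for all $k\in\Z^{d-1}\setminus\set0$.

\begin{cor}\label{Cor:Transition}
Let $V\in\cG$ and $\eps>0$, and let $\lambda\geq\lambda_0(V,\eps,\kappa,\tau)$. For almost every $\alpha\in DC$ and almost every $x$, the spectrum of $H_{\lambda,(1,\alpha),x}$ is
\begin{enumerate}
\item pure point, with exponentially decaying eigenfunctions, below $\lambda(\max V-\eps)$;
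\item purely absolutely continuous above $\lambda(\max V+\eps)$.
\end{enumerate}
\end{cor}

In the second region $L$ vanishes on the spectrum (Theorem \ref{Thm:Above}), so the range of positivity in Theorem \ref{Thm:Main}(a) is optimal.

Lower bounds for analytic cocycles have mostly been obtained in one of two ways. One is to move the phase into the complex domain until the cocycle is uniformly hyperbolic, as in \cite{SS}. The other is to estimate the cocycle at one finite scale and to propagate the estimate with large deviation bounds \cite{BG} and the Avalanche Principle of Goldstein and Schlag \cite{GS}. We take the second route. Its extension to arbitrary frequencies is due to Bourgain and Jitomirskaya \cite{BJ} on the circle, and to Bourgain \cite{Bourgain} and Powell \cite{Powell} on $\T^d$.

Section \ref{Sec:Outline} outlines the proof. Section \ref{Sec:PSH} contains two estimates for plurisubharmonic functions, and Section \ref{Sec:Finite} finds the asymptotics at a fixed length scale. In Section \ref{Sec:AP} we prove the form of the Avalanche Principle that we need, and in Section \ref{Sec:Scales} we use it to reach infinite scale. Theorem \ref{Thm:Exceptional} is proved in Section \ref{Sec:Exceptional}, and the other results in Section \ref{Sec:Proofs}. An appendix treats the energies above $\max V$.

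\section{An outline of the argument}\label{Sec:Outline}

On the lattice, the one-step transfer matrix divided by $\lambda$ converges to a singular cocycle, and large coupling asymptotics follow from a continuity theorem \cite{DKsing}. Here there is no limiting cocycle. The norm of $M_1(x)$ is exponentially large in $1/h$, at a rate which depends on $x$, and the entries oscillate on the scale $h$. So we cannot quote the continuity theorems of \cite{Bourgain,Powell}. We use instead the idea behind them.

That idea is that the Avalanche Principle does not require $T^{-1}\ln\norm{M_T(x)}$ to be close to a constant. It is enough that this function changes little between neighbouring blocks of the orbit, and plurisubharmonicity provides this even for Liouville frequencies. Fourier modes with $|k\cdot\omega|\gg1/T$ have been averaged out, and those with $|k\cdot\omega|\ll1/T$ have hardly moved. We implement this with errors that are linear in the size of the generator, so that they survive multiplication by $h$. In place of the successive toral automorphisms of \cite{Bourgain,Powell}, we count the dyadic scales at which some mode $|k|\leq K$ is of neither kind. There are only $O(\ln K)$ of them, whatever $\omega$ is (Lemma \ref{Lem:Shift}).

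We cross those scales with a large deviation estimate. It measures the deviation from the average of $\sqrt{(V-E)_+}$ along the orbit segment, rather than from a constant, and it involves no condition on $\omega$ (Lemma \ref{Lem:LDT}). The outcome is a finite-scale criterion which is uniform in both $h$ and $\omega$ (Theorem \ref{Thm:Scales}).

We may therefore fix $T$ first and let $h\to0$ afterwards. Only finitely many wells are then involved, and each contributes a factor $2\cos(S/h)$ to the transfer matrix. If no well is rigid, these factors are harmless for most $x$. This is the only place where the exceptional set enters.

\section{Two estimates for plurisubharmonic functions}\label{Sec:PSH}

Decreasing $\rho$ if necessary, we assume that $V$ is holomorphic near the closed strip $\T^d_\rho=\set{|\Im z_j|\leq\rho}$. The cocycle is generated by $h^{-1}\left(\begin{smallmatrix}0&1\\V-E&0\end{smallmatrix}\right)$. Let $\Lambda$ be any bound for the norm of this matrix on $\T^d_\rho$, and put
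\begin{equation}
u_T(z)=\frac1{\Lambda T}\ln\norm{M_T(z)}.
\end{equation}
Since $1\leq\norm{M_t^{\pm1}}\leq e^{\Lambda|t|}$, the function $u_T$ is continuous and plurisubharmonic, with $0\leq u_T\leq1$ on $\T^d_\rho$. The cocycle identity gives
\begin{gather}
u_{2T}(x)\leq\tfrac12\big(u_T(x)+u_T(x+T\omega)\big),\label{eq:subadd}\\
|u_T(x+t\omega)-u_T(x)|\leq2|t|/T.\label{eq:Lip}
\end{gather}

We use two classical facts. The first is Cartan's estimate \cite[Lecture 11]{Levin}: if $v\leq0$ is subharmonic in $|\zeta|<2$ and $v(0)\geq-m$, then
\begin{equation}\label{eq:Cartan}
\left|\set{t\in[-1,1]:v(t)<-s}\right|\leq Ce^{-cs/m}
\end{equation}
with absolute constants. The second is that a periodic subharmonic function of one variable, with values in $[0,1]$ on a strip of width $\rho$, has Fourier coefficients bounded by $C(\rho)/|k|$ \cite[Lemma 6.7]{DKbook}. Applying this in each variable and using Parseval's identity, as in \cite{Bourgain,Powell}, we get
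\begin{equation}\label{eq:tail}
\sum_{|k|>K}|\hat u_T(k)|^2\leq C(d,\rho)K^{-1}.
\end{equation}

We say that a function $G$ on $\T^d$ is \emph{$C_0$-H\"older} if $|G(x)-G(y)|\leq C_0\sum_j|x_j-y_j|^{1/2}$ for all $x,y\in\R^d$.

\begin{lemma}\label{Lem:LDT}
Suppose $G$ is $C_0$-H\"older, $u_T\leq G$ on $\T^d$, and $\avg{G-u_T}\leq\eps$. Then for $0<\gamma\leq1$,
\[
\left|\set{x\in\T^d:u_T(x)<G(x)-\gamma}\right|\leq C\exp\big(-c\gamma\eps^{-1/(2d+1)}\big),
\]
where $C$ and $c$ depend only on $d,\rho,C_0$.
\end{lemma}

\begin{proof}
We first show that, for $y\in\R^d$ and $|z_j-y_j|\leq\rho$,
\begin{equation}\label{eq:barrier}
u_T(z)\leq G(y)+\sqrt2\,C_1\sum_j|z_j-y_j|^{1/2},\qquad C_1=\max(C_0,\rho^{-1/2}).
\end{equation}
On $\pm\Im\zeta\geq0$ let $\beta(\zeta)=\sqrt2\,\Re\sqrt{\mp i\zeta}$. This function is harmonic in each open half plane, and $|\zeta|^{1/2}\leq\beta(\zeta)\leq\sqrt2|\zeta|^{1/2}$. Consider
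\[
u_T(z)-G(y)-C_1\sum_j\beta(z_j-y_j)
\]
on a product of upper or lower half discs of radius $\rho$ centered at the $y_j$. It is subharmonic in each variable. At a point of the product of the boundaries, either all $z_j$ are real or some $|z_j-y_j|=\rho$. In the first case the function is nonpositive because $u_T\leq G$. In the second it is nonpositive because $u_T\leq1$ and $G\geq0$. The maximum principle in each variable gives \eqref{eq:barrier}.

We may assume $\eps$ is small. Divide $\T^d$ into cubes of side $r$, where $\eps^{2/(2d+1)}\leq r\leq2\eps^{2/(2d+1)}$. Each cube $Q$ contains a point $y$ with $G(y)-u_T(y)\leq\eps r^{-d}\leq r^{1/2}$. For a unit vector $e\in\R^d$, put
\[
v(\zeta)=u_T(y+\sqrt d\,r\zeta e)-G(y)-C_2r^{1/2},\qquad|\zeta|<2.
\]
If $C_2\geq dC_0$ is large enough, then $v\leq0$ by \eqref{eq:barrier}. Also $v(0)\geq-(C_2+1)r^{1/2}$. At a point of $Q$ on this line where $u_T<G-\gamma$, we have $v<-\gamma$. Apply \eqref{eq:Cartan} and integrate over $e$ in polar coordinates. The set of such points of $Q$ then has measure at most $Cr^d\exp(-c\gamma r^{-1/2})$, and we sum over $Q$.
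\end{proof}

The next lemma is a summable version of the estimate for small translations in \cite[Section 2]{Powell}. Put
\[
s(T)=\sup_{|t|\leq3T}\norm{u_T(\cdot+t\omega)-u_T}_{L^2(\T^d)}.
\]

\begin{lemma}\label{Lem:Shift}
For all $\omega$, all $T>0$ and all $0<\theta\leq1/2$,
\[
\sum_{j\geq0}\min\set{\theta,s(2^jT)}\leq C(d,\rho)\,\theta\ln(1/\theta).
\]
\end{lemma}

\begin{proof}
For $K\geq2$, call a scale $T'$ \emph{$K$-resonant} if $K^{-1}\leq T'|k\cdot\omega|\leq K$ for some $k\in\Z^d$ with $|k|\leq K$.

Suppose $T'$ is not $K$-resonant and $|t|\leq3T'$. We split the sum
\[
\sum_k|\hat u_{T'}(k)|^2\,|e^{2\pi itk\cdot\omega}-1|^2
\]
into three parts. The modes $|k|>K$ contribute at most $C/K$, by \eqref{eq:tail}. The modes with $T'|k\cdot\omega|<K^{-1}$ contribute at most $(6\pi/K)^2$. The remaining modes have $T'|k\cdot\omega|>K$. They contribute at most $4/K^2$, because \eqref{eq:Lip} implies $\sum_k(T'k\cdot\omega)^2|\hat u_{T'}(k)|^2\leq1$. Hence
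\begin{equation}\label{eq:nonres}
s(T')\leq C_1K^{-1/2}
\end{equation}
for some $C_1=C_1(d,\rho)\geq1$.

Let $m$ be the least integer with $2^m>d\cdot d!\,K^{d+2}$. We claim that at most $dm$ of the scales $2^jT$ are $K$-resonant. If not, we find resonant indices $j_0<\dots<j_d$ with consecutive gaps at least $m$. The corresponding vectors $k_0,\dots,k_d$ satisfy
\[
0<|k_{i'}\cdot\omega|\leq K^22^{-m}|k_i\cdot\omega|\qquad(i<i').
\]
By Cramer's rule, these $d+1$ vectors of $\Z^d$ obey a nontrivial relation $\sum n_ik_i=0$ with integers $|n_i|\leq d!\,K^d$. If $i$ is the first index with $n_i\neq0$, then
\[
|k_i\cdot\omega|\leq\sum_{i'>i}|n_{i'}|\,|k_{i'}\cdot\omega|\leq d\cdot d!\,K^{d+2}2^{-m}|k_i\cdot\omega|,
\]
which is impossible. This proves the claim.

For $0<\sigma\leq1/2$, take $K=(C_1/\sigma)^2$. By the claim and \eqref{eq:nonres}, at most $C\ln(1/\sigma)$ indices $j$ have $s(2^jT)>\sigma$. Integrating this count over $0<\sigma<\theta$ proves the lemma.
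\end{proof}

\section{Finite-scale asymptotics}\label{Sec:Finite}

In this section $T$ is fixed and $h\to0$. The upper bound needs no hypothesis.

\begin{lemma}\label{Lem:Upper}
For $0<\eta\leq1$ and all $x$ and $T$,
\[
h\ln\norm{M_T(x)}\leq\int_0^T\sqrt{q_+}\,dt+T\Big(\sqrt\eta+\frac h\eta\norm{\partial_\omega V}_\infty\Big)+h\ln\frac{1+\norm{V-E}_\infty}\eta.
\]
In particular, $hL(\lambda,\omega,E)\leq\ell(E)+(1+\norm{\partial_\omega V}_\infty)h^{1/3}$ for $h\leq1$.
\end{lemma}

\begin{proof}
Let $p=\sqrt{q^2+\eta^2}$. For a nonzero real solution of \eqref{eq:ODE}, let $W=p\psi^2+(h\psi')^2$. Then $W'=p'\psi^2+2(p+q)\psi\psi'$, so
\[
\frac{W'}{2W}\leq\frac{|q'|}{2\eta}+\frac{p+q}{2h\sqrt p}.
\]
If $q\geq0$, then $(p+q)/(2\sqrt p)\leq\sqrt p\leq\sqrt q+\sqrt\eta$. If $q<0$, then $p+q\leq\eta\leq p$, and the same quotient is at most $\sqrt\eta$. Integrate, and use $\eta\leq p\leq1+\norm{V-E}_\infty$ at the two ends. For the last statement, average over $x$, divide by $T$, let $T\to\infty$, and take $\eta=h^{2/3}$.
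\end{proof}

For the lower bound we need the dependence of a well $(a,b)$ on the parameters. The endpoints vary analytically. After the substitution $t=a+(b-a)\sigma$ we have $-q=\sigma(1-\sigma)F$, with $F$ positive and analytic for $0\leq\sigma\leq1$. This shows that $S$ is analytic, as claimed in the introduction. Its derivative with respect to any parameter is
\begin{equation}\label{eq:dS}
\partial S=-\frac12\int_a^b\frac{\partial q}{\sqrt{-q}}\,dt.
\end{equation}

The next lemma is the classical WKB connection formula in matrix form. Let $\Pi=\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$.

\begin{lemma}\label{Lem:WKB}
Suppose that, for $(x,\omega,E)=(x_0,\omega_0,E_0)$, the function $q$ is positive at $t'$ and $t''$ and has only simple zeros in $[t',t'']$. Let $S_1,\dots,S_m$, $m\geq0$, be the actions of the wells in this interval. In the coordinates $Y=(|q|^{1/4}\psi,|q|^{-1/4}h\psi')$, the transfer matrix from $t'$ to $t''$ equals
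\[
\exp\Big(\frac1h\int_{t'}^{t''}\sqrt{q_+}\,dt\Big)\Big(\prod_{i=1}^m2\cos\frac{S_i}h\cdot\Pi+O(h)\Big),
\]
uniformly for $(x,\omega,E)$ near $(x_0,\omega_0,E_0)$.
\end{lemma}

\begin{proof}
Since $\Pi^2=\Pi$, we may subdivide the interval and assume $m\leq1$. We use two standard approximations. Both come with explicit error bounds, which are uniform for a compact smooth family of functions $q$ with simple zeros.

If $m=0$, the Liouville--Green theorem \cite[Ch.~6, Theorem 2.1]{Olver} gives solutions with
\[
Y(t)=\exp\Big(\pm\frac1h\int_{t'}^t\sqrt q\Big)\big((1,\pm1)+O(h)\big).
\]
This is the claim.

Let $m=1$, let $(a,b)$ be the well, and fix $t_0\in(a,b)$. Put
\[
\beta=\frac1h\int_{t'}^a\sqrt q,\qquad\theta=\frac1h\int_a^{t_0}\sqrt{-q}-\frac\pi4.
\]
The Airy approximation at a simple turning point \cite[Ch.~11, Theorem 3.1]{Olver}, together with the asymptotics of $\mathrm{Ai}$ and $\mathrm{Bi}$, gives two solutions with
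\begin{align*}
Y_1(t')&=\tfrac12e^{-\beta}\big((1,1)+O(h)\big),&Y_1(t_0)&=(\cos\theta,-\sin\theta)+O(h),\\
Y_2(t')&=e^{\beta}\big((1,-1)+O(h)\big),&Y_2(t_0)&=O(1).
\end{align*}
So the transfer matrix from $t'$ to $t_0$ is
\[
e^\beta\left[\begin{pmatrix}\cos\theta&\cos\theta\\-\sin\theta&-\sin\theta\end{pmatrix}+O(h)\right].
\]
Define $\beta'$ and $\theta'$ in the same way from $[b,t'']$ and $[t_0,b]$. Reversing time conjugates transfer matrices by $\operatorname{diag}(1,-1)$, and the inverse of a unimodular matrix is its adjugate. Therefore the transfer matrix from $t_0$ to $t''$ is
\[
e^{\beta'}\left[\begin{pmatrix}-\sin\theta'&\cos\theta'\\-\sin\theta'&\cos\theta'\end{pmatrix}+O(h)\right].
\]
The product is $e^{\beta+\beta'}\big(-2\sin(\theta+\theta')\Pi+O(h)\big)$, and $\theta+\theta'=S_1/h-\pi/2$.
\end{proof}

\begin{lemma}\label{Lem:Simple}
If $E$ is not flat and $\omega\neq0$, then for almost every $x$ all real zeros of $q$ are simple.
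\end{lemma}

\begin{proof}
We work in $\R^d$. We must show that $\set{V=E,\ \partial_\omega V=0}$ has a null projection to $\omega^\perp$. The part where $\nabla V=0$ is a countable union of manifolds of dimension at most $d-2$. The rest is the critical set of the projection restricted to the smooth hypersurface $\set{V=E,\ \nabla V\neq0}$, and Sard's theorem applies.
\end{proof}

Now fix $\omega_0\neq0$ and $E_0<E^*(\omega_0)$. By compactness there is $R$ such that every segment $\set{x+t\omega_0:0\leq t\leq R}$ meets $\set{V>E_0}$. For $|E-E_0|\leq1$ we take
\begin{equation}\label{eq:normal}
\Lambda=\frac{\Lambda_0}h,\qquad\Lambda_0=1+|E_0|+\sup_{\T^d_\rho}|V|,\qquad g=\frac{\sqrt{(V-E_0)_+}}{\Lambda_0}.
\end{equation}
Then $0\leq g\leq1$, and $g$ is $C_0$-H\"older for some $C_0$. For any function $g$ we write
\[
g_T(x)=\frac1T\int_0^Tg(x+t\omega)\,dt.
\]

\begin{lemma}\label{Lem:Finite}
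Suppose $E_0\notin\cE(V,\omega_0)$, and fix $T>2R$. As $(h,\omega,E)\to(0,\omega_0,E_0)$,
\[
\limsup\,\max_{\T^d}(u_T-g_T)\leq0,\qquad\liminf\avg{u_T}\geq\avg g-4R/T.
\]
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{Lem:Upper}, since $\eta$ is arbitrary.

At $(\omega_0,E_0)$, all wells belong to countably many analytic families, each parametrized by a ball of phases. No well is rigid, so in each family $\nabla_xS\neq0$ almost everywhere. By this and Lemma \ref{Lem:Simple}, for almost every $x_0$ the zeros of $q$ are simple and every well has $\nabla_xS\neq0$.

Fix such an $x_0$. Choose $t'\in[0,R]$ and $t''\in[T-R,T]$ at which $q>0$, and let $S_1,\dots,S_m$ be the actions of the wells between them. Let $U$ be a small cube about $x_0$. For $x\in U$ and $(\omega,E)$ near $(\omega_0,E_0)$, Lemma \ref{Lem:WKB} applies, and each $S_i$ has a partial derivative in $x$ which is bounded away from zero. Integrating first in that variable, we find for $h\leq1$ and $\delta>0$ that
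\[
\left|\set{x\in U:\min_i|\cos(S_i/h)|<\delta}\right|\leq C\delta,
\]
with $C$ independent of $h$ and $\delta$.

Fix $\delta$. Off this set, by Lemma \ref{Lem:WKB}, the transfer matrix from $t'$ to $t''$ has norm at least $c(\delta)\exp(h^{-1}\int_{t'}^{t''}\sqrt{q_+})$ for small $h$. Adding the two end intervals changes the logarithm of the norm by at most $2R\Lambda$. It changes $h^{-1}\int\sqrt{q_+}$ by at most the same amount. Thus $u_T\geq g_T-4R/T-o(1)$ on $U$, outside a set of measure $C\delta$.

Since $\delta$ is arbitrary, $(g_T-4R/T-u_T)_+$ tends to zero in measure on $U$. Countably many such cubes cover almost all of $\T^d$, and the function is bounded by $1$. So its integral tends to zero.
\end{proof}

\section{An Avalanche Principle for four matrices}\label{Sec:AP}

We only ever double the scale, so we need the Avalanche Principle of \cite{GS} for four matrices only. We need it, however, under a weak hypothesis and with an absolute additive error. The proof below uses a matrix form of the four point inequality of hyperbolic geometry. The link between the Avalanche Principle and negative curvature is due to Oreg\'on-Reyes \cite{OR}.

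\begin{lemma}\label{Lem:AP}
Let $A_1,\dots,A_4\in SL(2,\R)$, and put
\[
a_i=\ln\norm{A_i},\qquad b_i=\ln\norm{A_{i+1}A_i},\qquad w=\ln\norm{A_4A_3A_2A_1}.
\]
\begin{enumerate}
\item[(a)] If $b_i+b_{i+1}\geq a_i+a_{i+2}+2$ for $i=1,2$, then
\[
w\geq b_1+b_2+b_3-a_2-a_3-2.
\]
\item[(b)] If $|a_i-a_1|\leq\eta$ and $|b_i-b_1|\leq\eta$ for all $i$, then
\[
(w-b_1)_+\geq2(b_1-a_1)_+-4\eta-2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X,Y,Z\in SL(2,\R)$. Take unit row vectors $\xi,\xi'$ and unit column vectors $v,v'$. Multiply the matrix with rows $\xi,\xi'Z$, the matrix $Y$, and the matrix with columns $Xv,v'$, and take the determinant. This gives
\[
\left|(\xi YXv)(\xi'ZYv')-(\xi Yv')(\xi'ZYXv)\right|\leq\norm X\norm Z.
\]
Maximizing the first product, we obtain
\begin{equation}\label{eq:four}
\norm{YX}\norm{ZY}\leq\norm Y\norm{ZYX}+\norm X\norm Z.
\end{equation}

For (a), apply \eqref{eq:four} to $(A_1,A_2,A_3)$. The hypothesis with $i=1$ gives $\norm{A_3A_2A_1}\geq\frac12e^{b_1+b_2-a_2}$. Next apply \eqref{eq:four} to $(A_2A_1,A_3,A_4)$ and use the hypothesis with $i=2$:
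\[
\tfrac12e^{b_1+b_2+b_3-a_2}\leq e^{a_3+w}+e^{b_1+a_4}\leq e^{a_3+w}+e^{-2}e^{b_1+b_2+b_3-a_2}.
\]
Since $\frac12-e^{-2}>e^{-2}$, (a) follows.

For (b), if $b_1-a_1\leq2\eta+1$, then the right side is nonpositive. Otherwise the hypothesis of (a) holds, and (a) gives $w-b_1\geq2(b_1-a_1)-4\eta-2$.
\end{proof}

\section{Passing to larger scales: arbitrary frequencies}\label{Sec:Scales}

The following criterion is the main step. Note that $\eps_0$ depends neither on $\omega$ nor on $\Lambda$.

\begin{thm}\label{Thm:Scales}
Given $0<\gamma\leq1$ and $C_0$, there is $\eps_0=\eps_0(d,\rho,\gamma,C_0)>0$ with the following property. Let $g$ be $C_0$-H\"older and $0<\eps\leq\eps_0$. Suppose that, for some $T$,
\begin{enumerate}
\item[(i)] $g_T\geq\gamma$ on $\T^d$;
\item[(ii)] $u_T\leq g_T+\eps$ on $\T^d$;
\item[(iii)] $\avg{u_{2T}}\geq\avg g-\eps$;
\item[(iv)] $\Lambda T\geq1/\eps$.
\end{enumerate}
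Then $L(\lambda,\omega,E)\geq\Lambda(\avg g-6\eps)$.
\end{thm}

\begin{proof}
Let $T_j=2^jT$. The averages $g_T$ satisfy \eqref{eq:subadd} with equality, so (i) and (ii) hold at every scale $T_j$. Put
\[
l_j=\avg{u_{T_j}},\qquad D_j=\avg{(2u_{T_{j+1}}-u_{T_j})_+},\qquad s_j=s(T_j).
\]
The sequence $l_j$ decreases to $L/\Lambda$. Hence
\begin{equation}\label{eq:trivial}
\min\set{D_j,l_{j+1}}\geq2l_{j+1}-l_j.
\end{equation}
In particular, (ii) and (iii) give $D_0\geq\avg g-3\eps$.

We will apply Lemma \ref{Lem:AP} to $A_i=M_{T_j}(x_i)$, where $x_i=x+(i-1)T_j\omega$. In its notation,
\[
a_i=\Lambda T_j\,u_{T_j}(x_i),\qquad b_i=2\Lambda T_j\,u_{T_{j+1}}(x_i),\qquad w=4\Lambda T_j\,u_{T_{j+2}}(x).
\]

\emph{First comparison.} Take $\eta=\sum_i|a_i-a_1|+\sum_i|b_i-b_1|$ in part (b). Then $\avg\eta\leq\Lambda T_j(3s_j+4s_{j+1})$. Divide by $2\Lambda T_j$, integrate, and use (iv). For every $j$ we get
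\begin{equation}\label{eq:first}
D_{j+1}\geq D_j-2^{-j}\eps-8(s_j+s_{j+1}).
\end{equation}

\emph{Second comparison.} Suppose that $l_{j+1}\geq\avg g-6\eps$. Apply Lemma \ref{Lem:LDT} at scale $T_{j+1}$ with $G=g_{T_{j+1}}+\eps$. This function is $C_0$-H\"older, and $\avg{G-u_{T_{j+1}}}\leq7\eps$. If $\eps_0$ is small enough, we conclude that $u_{T_{j+1}}\geq g_{T_{j+1}}-\gamma/8$ outside a set of measure $\eps^2$.

Write $G_i=g_{T_j}(x_i)\geq\gamma$. There is then a set $F$, whose complement has measure at most $3\eps^2$, on which
\[
\frac{b_i}{\Lambda T_j}\geq G_i+G_{i+1}-\frac\gamma4\quad(i\leq3),\qquad\frac{a_i}{\Lambda T_j}\leq G_i+\eps\quad(i\leq4).
\]
We may assume $\eps_0\leq\gamma/4$. On $F$ we then have $b_1\geq a_1$ and, for $i=1,2$,
\[
b_i+b_{i+1}-a_i-a_{i+2}\geq\Lambda T_j\big(2G_{i+1}-\gamma/2-2\eps\big)\geq\gamma/\eps\geq2.
\]
The inequality $b_1\geq a_1$ says that $2u_{T_{j+1}}-u_{T_j}\geq0$ on $F$. This function is at least $-1$ everywhere, so
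\[
2l_{j+1}-l_j\geq D_j-3\eps^2.
\]
By Lemma \ref{Lem:AP}(a), the function $(w-b_1-b_2-b_3+a_2+a_3)/(2\Lambda T_j)$ is at least $-2^{-j}\eps$ on $F$. It is at least $-3$ everywhere, so
\[
2l_{j+2}-3l_{j+1}+l_j\geq-2^{-j}\eps-9\eps^2.
\]
Adding the last two inequalities and using \eqref{eq:trivial} at index $j+1$, we obtain
\begin{equation}\label{eq:second}
\min\set{D_{j+1},l_{j+2}}\geq D_j-2^{-j}\eps-12\eps^2.
\end{equation}

\emph{Induction.} We claim that $l_{n+1}\geq\avg g-6\eps$ for all $n\geq0$. For $n=0$ this follows from (iii). Suppose it holds for $n$. Since $l_j$ is decreasing, \eqref{eq:second} is available for all $j\leq n$. For $j<n$ use the better of \eqref{eq:first} and \eqref{eq:second}, and for $j=n$ use \eqref{eq:second}. By Lemma \ref{Lem:Shift} with $\theta=\eps^2$,
\begin{align*}
l_{n+2}&\geq D_0-2\eps-12\eps^2-12\sum_{j\geq0}\min\set{\eps^2,s_j+s_{j+1}}\\
&\geq\avg g-5\eps-C\eps^2\ln(1/\eps).
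\end{align*}
This is at least $\avg g-6\eps$ if $\eps_0$ is small. The claim follows, and we let $n\to\infty$.
\end{proof}

\section{The exceptional energies}\label{Sec:Exceptional}

This section concerns only the geometry of $V$. An analytic function on $\T^d$ has finitely many critical values, so there are finitely many flat energies. It remains to study rigid wells.

\begin{proof}[Proof of Theorem \ref{Thm:Exceptional}(a) and (b)]
Fix $\omega$ and $E_1<E^*(\omega)$. Wells with $E<E_1$ have uniformly bounded length. Moving $x$ along the flow, we may consider only wells that contain $t=0$. Let $\Omega$ be the set of $(x,E)$ with $E<E_1$ for which there is such a well. It is open, bounded and subanalytic, and $S(x,E)$ is analytic on it.

The number $S(x,E)$ is the area of a fiber in a bounded subanalytic family of plane sets. By \cite{CLR}, such an area is a polynomial in globally subanalytic functions and their logarithms. So $S$ is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DM}. The set $Z\subset\Omega$ of rigid wells is then definable, and its fibers over the $E$ axis are open in $\T^d$.

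Suppose that infinitely many fibers are nonempty. By o-minimality they are nonempty over an interval. Then $Z$ has dimension $d+1$, so it has an interior point. Thus there are a ball $U$ and an open interval $I$ with $U\times I\subset\Omega$ such that
\begin{equation}\label{eq:box}
S(x,E)\text{ does not depend on }x\text{ for }(x,E)\in U\times I.
\end{equation}
We show that \eqref{eq:box} is impossible in case (a), and that in case (b) it confines $\omega$ to countably many hyperplanes.

(a) Fix $E_2\in I$. For $x\in U$ let $J_x$ be the well at energy $E_2$. Let $e(x)<E_2$ be the largest critical value of $t\mapsto V(x+t\omega)$ on $J_x$. For $e(x)<E\leq E_2$, the set $\set{t\in J_x:V(x+t\omega)<E}$ is a single well. Its action $S_x(E)$ is positive and analytic on $(e(x),E_2]$. By \eqref{eq:box}, all the functions $S_x$ agree near $E_2$.

As $E\downarrow e(x)$, the well shrinks to a closed interval which contains a multiple zero of $V(x+t\omega)-e(x)$. If this interval is a point, then $S_x(E)\to0$. If not, then $S_x'(E)\to\infty$, by \eqref{eq:dS} and Fatou's lemma. In both cases $S_x$ has no positive analytic continuation through $e(x)$. This rules out $e(x')<e(x)$ for $x,x'\in U$, so $e(x)$ is a constant $e$.

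Thus $V(x+t\omega)-e$ has a multiple zero for every $x\in U$. By Lemma \ref{Lem:Simple}, $e$ is flat, contrary to the hypothesis.

(b) Fix a rational $E\in I$, and let $W$ be the component of $\set{x:(x,E)\in\Omega}$ which contains $U$. By \eqref{eq:box} and analyticity, $\nabla_xS$ vanishes on a whole component of $\Omega$. Hence both
\[
S=\int_a^b|q|^{1/2}\,dt\qquad\text{and}\qquad2\partial_ES=\int_a^b|q|^{-1/2}\,dt
\]
are constant on $W$. Let $\Gamma\subset\T^d$ be the set of left endpoints $x+a\omega$ of these wells. It is a connected hypersurface transverse to $\omega$.

We claim that $\Gamma$ is compact. Let $p_n\in\Gamma$ converge to $p$, and assume that the lengths of their wells converge to $b$. Then $q(t)=V(p+t\omega)-E$ is nonpositive on $[0,b]$ and vanishes at both ends. The constancy of $S$ gives $b>0$. The constancy of $\partial_ES$ and Fatou's lemma give $\int_0^b|q|^{-1/2}<\infty$, so $q$ has no multiple zero in $[0,b]$. Therefore $(0,b)$ is a well. Its midpoint is a limit of points of $W$, so it lies in $W$, and $p\in\Gamma$.

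Let $\tilde\Gamma$ be a component of the lift of $\Gamma$ to $\R^d$, and let $G\subset\Z^d$ be its stabilizer. The manifold $\tilde\Gamma$ is complete and uniformly transverse to $\omega$. Its projection to $\omega^\perp$ is thus a covering map, and hence a diffeomorphism. Since $\tilde\Gamma/G$ is compact, $G$ projects isomorphically onto a lattice in $\omega^\perp$. So $G$ spans a hyperplane $k^\perp$, with $k\in\Z^d$ primitive and $k\cdot\omega\neq0$.

The wells which start on $\tilde\Gamma$ fill a component $\tilde W$ of $\set{V<E}\subset\R^d$. Every line parallel to $\omega$ meets $\tilde W$ in exactly one well. The function $f=\mathbf 1_{\tilde W}\sqrt{E-V}$ is continuous and compactly supported on the cylinder $\R^d/G$, and it has the same integral along all these lines. Its Fourier transform is defined on
\[
G^*=\set{\xi\in\R^d:\xi\cdot G\subset\Z},
\]
which is a countable union of lines parallel to $k$, and it is analytic on each line. By Fubini's theorem,
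\begin{equation}\label{eq:slice}
\hat f(\xi)=0\qquad\text{if }\xi\in G^*\setminus\set0\text{ and }\xi\cdot\omega=0.
\end{equation}

If $\hat f$ vanished on all of these lines other than $\R k$, then $f$ would be a function of $k\cdot x$. By analyticity so would $V$, which is excluded. So we can choose a line in $G^*$, other than $\R k$, on which $\hat f$ has only countably many zeros $\xi_n$. This choice depends only on $(E,\tilde W,G)$. The line meets $\omega^\perp$, so \eqref{eq:slice} shows that $\xi_n\cdot\omega=0$ for some $n$. Finally, there are only countably many triples consisting of a rational number $E$, a component of $\set{V<E}$, and a subgroup of $\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Exceptional}(c)]
Morse functions have no flat energies. They form an open, dense and prevalent set, by Sard's theorem applied to perturbations by $\cos2\pi x_j$ and $\sin2\pi x_j$.

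Consider a well $(a,b)$ of some $(V,x,\omega,E)$, and choose a coordinate direction $x_i$ which is not parallel to $\omega$. Near this point define the smooth map
\[
\Phi(V,x,\omega,E)=\big(\partial_{x_i}^nS\big)_{n=1}^{2d+2}\in\R^{2d+2}.
\]
It vanishes whenever the well is rigid. By \eqref{eq:dS}, its derivative in $V$ in the direction $f$ is $(\partial_{x_i}^nI_f)_{n=1}^{2d+2}$, where
\[
I_f(x)=-\frac12\int_a^b\frac{f(x+t\omega)}{\sqrt{E-V(x+t\omega)}}\,dt.
\]
The substitution preceding \eqref{eq:dS} shows that this derivative is continuous in $f$ for the $C^{2d+2}$ norm.

The segment $\set{x+t\omega:a\leq t\leq b}$ is embedded in $\T^d$, since $a$ is the only zero of $q$ in $[a,b]$ with $q'<0$. Take $f$ smooth and supported in a small flow box about an interior point of the segment. In this way we can make $I_f$ agree near $x$ with any smooth function that is constant along $\omega$. So the derivative is onto for smooth $f$. By density, it is onto when restricted to some finite dimensional space $P$ of trigonometric polynomials. This remains true on a closed neighbourhood $N_1\times N_2$ of $V$ and $(x,\omega,E)$, with $N_2$ compact.

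Let $B$ be the set of potentials in $N_1$ for which $\Phi$ vanishes somewhere on $N_2$. It is closed. Its intersection with any translate of $P$ lies in the projection of a manifold of dimension $\dim P+(2d+1)-(2d+2)$, and so has measure zero in that translate. Thus $B$ is nowhere dense and has prevalent complement. The set of all $(V,x,\omega,E,a,b)$ describing a well is a separable metric space, so countably many of these neighbourhoods cover it. We remove the corresponding sets $B$.
\end{proof}

Next we check the model of \cite{FSW,SS} directly.

\begin{lemma}\label{Lem:Cos}
Let $V=\cos2\pi x_1+\cos2\pi x_2$. Then $E_*=0$, and $\cE(V,\omega)\cap(-\infty,0]$ is empty for every $\omega\neq0$. If $\omega$ is rationally independent, then $\cE(V,\omega)$ is empty.
\end{lemma}

\begin{proof}
The critical points are isolated, so no energy is flat. Wells occur only for $|E|<2$. Let $y$ be a linear coordinate on $\R^2$ which is constant along $\omega$. In the variables given by $x=(\frac12,\frac12)+\frac1{2\pi}(\xi+\eta,\xi-\eta)$, we have $V=-2\cos\xi\cos\eta$. The set $\set{V\leq E}\subset\R^2$ has bounded components for $E<0$ and contains lines for $E=0$. So $E_*=0$.

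Let $-2<E\leq0$. On the square $|\xi|,|\eta|<\pi/2$, the function $\varphi=\ln(2\cos\xi\cos\eta)$ has Hessian at most $-\mathrm{Id}$. The components of $\set{V<E}$ are integer translates of the convex set $W=\set{e^\varphi>|E|}$. On $W$ we have $\ln(E-V)=F(\varphi)$, where $F(s)=\ln(e^s+E)$ satisfies $F'\geq1$ and $F''\leq0$. Hence $\mathbf 1_W\sqrt{E-V}\,e^{cy^2}$ is log-concave for some $c>0$. Marginals of log-concave functions are log-concave \cite{Prekopa}, so $S(y)e^{cy^2}$ is log-concave. Therefore $S$ is not a positive constant on any interval.

Now let $0<E<2$, with $\omega$ rationally independent. The same computation for $-V$ shows that $\set{V=E}\subset\T^2$ is a single oval with nonvanishing curvature, enclosing $\set{V>E}$. It is symmetric under $x\mapsto-x$. So it is tangent to $\omega$ at exactly two points $\pm p$, which we label so that
\[
\partial_\omega^2V(p)=\partial_\omega^2V(-p)<0,\qquad\partial_yV(p)=-\partial_yV(-p)>0.
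\]

Suppose there is a rigid well. Continue it for increasing $y$ over a maximal interval $y<y_*$. Its action remains constant. Its endpoints move monotonically along fixed ovals in $\R^2$, so $y_*$ is finite and the wells converge to a closed segment of positive length. By maximality this segment passes through $p$ or $-p$. It passes through each at most once, since $\omega$ is rationally independent.

Near such a passage, the Morse lemma gives a coordinate $\sigma$ along the lines in which $E-V=\mu(y)+\sigma^2$, with $\mu(y)\sim\partial_yV(\pm p)(y_*-y)$. Near $p$ we have $\mu>0$, so the well runs over both signs of $\sigma$. Near $-p$ we have $\mu<0$, so the well ends there and covers only one sign. Also, as $\mu\to0$,
\[
\int_{-1}^1\frac{d\sigma}{\sqrt{\sigma^2+|\mu|}}\sim\ln\frac1{|\mu|},\qquad\int_{\sqrt{|\mu|}}^1\frac{d\sigma}{\sqrt{\sigma^2-|\mu|}}\sim\frac12\ln\frac1{|\mu|}.
\]
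Consider the integral \eqref{eq:dS} for $S'(y)$, divided by $\ln\frac1{y_*-y}$. A passage through $p$ contributes $-2K+o(1)$, and a passage through $-p$ contributes $K+o(1)$, with the same $K>0$. The rest of the well contributes $o(1)$. So the quotient tends to $-2K$, $K$ or $-K$. This contradicts $S'=0$.
\end{proof}

\section{Proof of the asymptotics}\label{Sec:Proofs}

\begin{proof}[Proof of Theorem \ref{Thm:General}]
The upper bound follows from Lemma \ref{Lem:Upper} and the continuity of $\ell$.

For the lower bound, take $R,\Lambda_0,\Lambda$ and $g$ as in Section \ref{Sec:Finite}. At $\omega=\omega_0$ the function $g_R$ is continuous and positive, say $g_R\geq4\gamma$. Then $g_T\geq2\gamma$ at $\omega=\omega_0$ for all $T\geq R$. Let $0<\eps\leq\eps_0(d,\rho,\gamma,C_0)$ with $\eps<1$, and fix $T>2R/\eps$.

Let $(h,\omega,E)$ be close enough to $(0,\omega_0,E_0)$. Then hypothesis (i) of Theorem \ref{Thm:Scales} holds by continuity. Hypotheses (ii) and (iii) hold by Lemma \ref{Lem:Finite} at the scales $T$ and $2T$. Hypothesis (iv) holds because $\Lambda\to\infty$. Therefore
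\[
hL(\lambda,\omega,E)\geq\Lambda_0(\avg g-6\eps)=\ell(E_0)-6\Lambda_0\eps,
\]
and $\eps$ is arbitrarily small.
\end{proof}

We record two elementary facts. Rescaling time gives
\begin{equation}\label{eq:scale}
L(\lambda,r\omega,E)=rL(r^{-2}\lambda,\omega,E),\qquad r>0.
\end{equation}
Comparing the solution with data $(1,0)$ to a hyperbolic cosine gives
\begin{equation}\label{eq:below}
hL(\lambda,\omega,E)\geq\sqrt{\min V-E},\qquad E\leq\min V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Let $\cG$ consist of the nonconstant $V\in C_\rho$ such that $\cE(V,\omega)$ is empty for rationally independent $\omega$ and is disjoint from $(-\infty,E_*)$ for all $\omega\ne0$. By Theorem \ref{Thm:Exceptional}(c) and Lemma \ref{Lem:Cos}, this set is residual and prevalent, and it contains the sum of two cosines.

The upper bound of Lemma \ref{Lem:Upper} is uniform in $E$ and in bounded $\omega$. For the lower bound, fix $\delta>0$. Since $\ell(E)\leq\sqrt{(\max V-E)_+}$, the inequality $hL\geq\ell(E)-\delta$ is trivial for $E\geq\max V-\delta^2$. By \eqref{eq:below}, it also holds for all $E$ below some $E_1=E_1(\delta)$.

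The convergence in Theorem \ref{Thm:General} is joint in $(\lambda,\omega,E)$. It is therefore uniform on any compact set of pairs $(\omega_0,E_0)$ which satisfy the hypotheses of that theorem. For (a), take the product of a compact set of rationally independent frequencies with $[E_1,\max V-\delta^2]$. For (b), take the product of the unit sphere with $[E_1,E_*-\eps]$, and extend to $0<|\omega|\leq1$ by \eqref{eq:scale}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Bottom}]
An energy $E_0\leq\min V$ has no wells. By hypothesis it is not flat, and $E_0<E_*$. So Theorem \ref{Thm:General} applies at every point of $\set{|\omega|=1}\times[\min V-1,\min V]$. By compactness, $hL\geq\ell(\min V)/2>0$ on a neighbourhood of this set for all large $\lambda$. Now use \eqref{eq:scale} and \eqref{eq:below}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Transition}]
Binder, Kinzebulatov and Voda \cite{BKV} proved the following for $-d^2/dt^2+W(t,\theta+t\alpha)$, with $W$ real analytic on $\T\times\T^{d-1}$. If the Lyapunov exponent is positive on $DC\times[E',E'']$, then for almost all $\theta$ and almost all $\alpha\in DC$, the spectrum in $[E',E'']$ is pure point with exponentially decaying eigenfunctions.

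The frequencies $(1,\alpha)$, $\alpha\in DC$, form a compact set of rationally independent vectors. By Theorem \ref{Thm:Main}(a), for large $\lambda$ the hypothesis above holds with $W=\lambda V$ and $[E',E'']=[\lambda\min V,\lambda(\max V-\eps)]$. Moving the phase along the flow is a unitary equivalence, so (1) holds for almost every $x\in\T^d$. Part (2) is contained in Theorem \ref{Thm:Above}.
\end{proof}

\appendix

\section{Energies above the maximum of the potential}

Here we combine the classical WKB normal form with Eliasson's theory. No nondegeneracy of $V$ is needed.

\begin{thm}\label{Thm:Above}
Let $D$ be a compact set of frequencies satisfying $|k\cdot\omega|\geq\kappa|k|^{-\tau}$ for all $k\neq0$, where $\tau>d$. Let $\eps>0$, $\lambda\geq\lambda_0(V,D,\eps)$ and $\omega\in D$. Then the Lyapunov exponent vanishes on the part of the spectrum of $H_{\lambda,\omega,x}$ above $\lambda(\max V+\eps)$. For almost every $x$, this part is purely absolutely continuous.
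\end{thm}

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The rotation number $\varrho$ of a quasiperiodic linear system in the plane is the mean clockwise angular velocity of its solutions. Call it \emph{Diophantine} if, for some $c>0$, we have $|\varrho-\pi k\cdot\omega|\geq c(1+|k|)^{-\tau}$ for all $k\in\Z^d$. Almost every real number has this property.

We use Eliasson's reducibility theorem \cite{Eliasson} in the form given by Chavaudret \cite{Chavaudret}. There are $m$ and $\delta>0$, depending only on $D$, with the following property. If $F:\T^d\to sl(2,\R)$ has $\norm F_{C^m}<\delta$ and the system $Z'=(J+F(x+t\omega))Z$ has Diophantine rotation number, then it is conjugate to a constant system by a continuous quasiperiodic change of variables. The constant system then has nonzero rotation number, so all solutions are bounded.

\begin{proof}[Proof of Theorem \ref{Thm:Above}]
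For $E\geq\max V+\eps$, put
\[
Q=\frac{E-V}{E-\min V},\qquad\hbar=\big(\lambda(E-\min V)\big)^{-1/2}\leq(\lambda\eps)^{-1/2}.
\]
Then $Q$ is bounded away from zero and bounded in every $C^r$, uniformly in $E$. The equation is $\hbar^2\psi''=-Q\psi$. In the next two paragraphs, $O(\cdot)$ refers to any fixed $C^r$ norm and is uniform in $E$ and $\omega\in D$.

Define $w_0=i\sqrt Q$ and $w_{n+1}=i\sqrt{Q+\hbar\partial_\omega w_n}$. By induction, $w_n-w_{n-1}=O(\hbar^n)$. Take $n=m+1$ and write $w=w_n=a+ib$, so that $b=\sqrt Q+O(\hbar)>0$. Then
\[
\hbar\partial_\omega w+w^2+Q=\hbar\partial_\omega(w_n-w_{n-1})=O(\hbar^{m+2}).
\]
The imaginary part of this identity is $\hbar\partial_\omega b+2ab=O(\hbar^{m+2})$. Hence the vector $\zeta=b^{-1/2}(1,w)^{\mathsf T}$ satisfies
\[
\begin{pmatrix}0&1\\-Q&0\end{pmatrix}\zeta-\hbar\partial_\omega\zeta=ib\,\zeta+O(\hbar^{m+2}).
\]

Let $B=b^{-1/2}\left(\begin{smallmatrix}1&0\\a&b\end{smallmatrix}\right)$ be the unimodular matrix with columns $\Re\zeta$ and $\Im\zeta$. The substitution $(\psi,\hbar\psi')^{\mathsf T}=BZ$ gives $Z'=\big(\hbar^{-1}bJ+O(\hbar^{m+1})\big)Z$. By the Diophantine condition, $\partial_\omega f=b-\avg b$ has a solution $f=O(1)$. Since $d\geq2$, there is $k\in\Z^d$ with $|k|\leq C/\hbar$ and
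\[
\left|\hbar^{-1}\avg b-2\pi k\cdot\omega-1\right|<\delta/2.
\]

Conjugate by the rotation $\exp\big((f/\hbar+2\pi k\cdot x)J\big)$. This costs a factor of at most $C\hbar^{-m}$ in the $C^m$ norm of the error. For large $\lambda$, the new system is within $\delta$ of $J$ in $C^m$. Its rotation number differs from that of \eqref{eq:ODE} by $2\pi k\cdot\omega$. So all solutions of \eqref{eq:ODE} are bounded, for every $x$, whenever $E\geq\max V+\eps$ and the rotation number at $E$ is Diophantine.

The integrated density of states is $N=\varrho/\pi$. It is continuous, and the support of $dN$ is the spectrum \cite{JM}. The image of $dN$ under $N$ is Lebesgue measure, so the energies whose rotation number is not Diophantine form a $dN$-null set. Since $dN$ is the phase average of the spectral measure per unit length, the spectral projection of $H_{\lambda,\omega,x}$ on this set vanishes for almost every $x$. On a set of energies where all solutions are bounded, the spectral measures are purely absolutely continuous \cite{Gilbert,Simon}. This proves the second assertion.

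The same argument shows that $L=0$ on a dense subset of the spectrum above $\lambda(\max V+\eps)$. The exponent of an analytic quasiperiodic cocycle over a fixed translation depends continuously on the cocycle \cite{Bourgain,Powell}. Applied to the first return map to $\set{x_1=0}$, this shows that $L$ is continuous in $E$, and the first assertion follows.
\end{proof}

\end{document}
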